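\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\RR}{\mathcal R}
\newcommand{\DD}{\mathcal D}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{Anomalous dissipation and selection in Euler flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct weak solutions of the unforced Euler equations on $\T^3$ for which the vanishing diffusivity limit of a passive scalar exists and is dissipative. For every $L^2$ datum the scalars converge in $C_tL^2_x$, with no passage to a subsequence. The variance of the limit is continuous and drops by a definite fraction on every time interval. The drift can be taken in $C^\beta_{x,t}$ for any $\beta<1/3$, or in $L^1_tC^\beta_x$ for any $\beta<1$. The second range is optimal.
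\end{abstract}

\maketitle

\section{Introduction}

Let $u$ be a divergence-free field on $\T^3\times[0,T]$ and let $\kappa>0$. A passive scalar carried by $u$ solves
\begin{equation}\label{e:ad}
\partial_t\rho_\kappa+u\cdot\nabla\rho_\kappa=\kappa\Delta\rho_\kappa,\qquad \rho_\kappa|_{t=0}=\rho_{in},
\end{equation}
and, with $\|\cdot\|$ the $L^2$ norm, its variance obeys
\begin{equation}\label{e:energy}
\|\rho_\kappa(s)\|^2-\|\rho_\kappa(t)\|^2=2\kappa\int_s^t\|\nabla\rho_\kappa\|^2 .
\end{equation}
The zeroth law of scalar turbulence predicts that for a turbulent drift this quantity has a positive limit as $\kappa\to0$. Two things are asserted: the dissipation does not disappear, and it forgets the value of $\kappa$. We study drifts that solve the Euler equations
\begin{equation}\label{e:euler}
\partial_tu+\dv(u\otimes u)+\nabla p=0,\qquad \dv u=0 .
\end{equation}

Burczak, Sz\'ekelyhidi and Wu \cite{BSW} proved the first assertion along a sequence of diffusivities. For each $\beta<1/3$ they found a weak solution $u\in C^\beta$ such that $\limsup_{\kappa\to0}\kappa\int_0^t\|\nabla\rho_\kappa\|^2\ge c\|\rho_{in}\|^2$ for all mean-zero $H^1$ data, where $c>0$ depends on $t$ and on the length scale of the datum. We construct Euler flows for which the limit itself exists, and we pass the exponent $1/3$ in a time-integrated norm.

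\begin{theorem}\label{t:main}
Let $\bar u$ be a smooth mean-zero solution of \eqref{e:euler} on $\T^3\times[0,T]$, for instance $\bar u=0$, and let $\varepsilon>0$. Let $X$ be one of the spaces
\begin{itemize}
\item[(A)] $C^\beta(\T^3\times[0,T])$, with $0<\beta<1/3$;
\item[(B)] $L^p(0,T;C^\beta)\cap L^2(0,T;C^0)$, with $1\le p<2$ and $0<\beta<2/p-1$.
\end{itemize}
There are a weak solution $u\in X$ of \eqref{e:euler} with $\|u-\bar u\|_X\le\varepsilon$, and numbers $c_\tau>0$ for $0<\tau\le T$, such that the following holds for every mean-zero $\rho_{in}\in L^2(\T^3)$.
\begin{itemize}
\item[(i)] As $\kappa\to0$, $\rho_\kappa$ converges in $C([0,T];L^2)$ to a weak solution $\rho$ of $\partial_t\rho+u\cdot\nabla\rho=0$.
\item[(ii)] For all $0\le s<t\le T$,
\[
\lim_{\kappa\to0}\kappa\int_s^t\|\nabla\rho_\kappa\|^2=\tfrac12\big(\|\rho(s)\|^2-\|\rho(t)\|^2\big)\ge c_{t-s}\|\rho(s)\|^2 .
\]
In fact $\kappa\int_s^t\|\nabla\rho_\kappa\|^2\ge c_{t-s}\|\rho_\kappa(s)\|^2$ for every $\kappa>0$.
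\item[(iii)] In case (A) one can take $c_\tau=c\,\tau^{\frac2{1-\beta}+\varepsilon}$, and $\|\rho_\kappa(T)-\rho(T)\|\le C\kappa^\gamma\|\rho_{in}\|$. Here $c,C,\gamma>0$ do not depend on the datum.
\end{itemize}
\end{theorem}

\subsection{Selection and continuous-in-time dissipation}
By (i), vanishing diffusivity selects one solution of the transport equation. Its variance is continuous, so no dissipation is concentrated at an instant. By (ii) the variance is strictly decreasing for as long as it is positive.

The exponent in (iii) is Richardson's, and it is optimal up to $\varepsilon$. Indeed, for any drift in $L^\infty_tC^\beta_x$, Lemma~\ref{l:pert}, applied with a mollification of $u$ at scale $t^{1/(1-\beta)}$, bounds the limiting dissipation on $[0,t]$ by $Ct^{2/(1-\beta)}\|\nabla\rho_{in}\|^2$.

\subsection{Beyond the Onsager exponent}
Case (B) goes past $1/3$ as soon as $p<3/2$. For $p=1$ it covers all $\beta<1$. This is the whole range, since drifts in $L^1_tC^1_x$ cause no anomalous dissipation.

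We do not know whether (A) holds for some $\beta\ge1/3$. Above $1/3$ kinetic energy is conserved \cite{CET}, whereas our construction creates and removes it at all scales. Also, unlike \cite{BSW}, we do not prescribe the kinetic energy.

\subsection{Earlier work and the method}
Examples based on mixing \cite{DEIJ,CCS,EL} dissipate at a singular time. Armstrong and Vicol \cite{AV} obtained dissipation continuous in time by iterated homogenization, the method that \cite{BSW} combines with convex integration. The later paper \cite{BSW2} adds optimal H\"older bounds on the scalar, for drifts that are not required to solve \eqref{e:euler}. The results of \cite{AV,BSW,BSW2} hold along special sequences of diffusivities, and \cite{BSW2} points out that this restriction appears hard to remove within that method. Selection is known to fail for the fields of \cite{AV,CCS,HT}. Hess-Childs and Rowan \cite{HCR1,HCR2} built explicit drifts in $L^\infty_tC^\beta_x$, $\beta<1$, that dissipate all data totally as $\kappa\to0$. These are not Euler flows, and they dissipate at singular times.

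As in \cite{HCR1,HCR2}, we nest stirring episodes in time. Each episode contains a brief kick by three sine shears, placed between two finer episodes. The finer episodes erase the oscillations that the kick creates. The kick therefore acts as an explicit Fourier multiplier that does not depend on $\kappa$, and this is the source of selection. The structure survives errors that are small in $L^1_tL^\infty_x$, which leaves room for convex integration. For that part we use Isett's gluing \cite{Is} in the form of \cite{BDSV}, Mikado flows \cite{DS}, and short gluing intervals as in \cite{BCV,DH}. Case (B) uses the time-concentrated perturbations of Cheskidov and Luo \cite{CL}.

\subsection{Notation}
We take $\T^3=\R^3/2\pi\Z^3$. The spatial $C^r$ norm is $\|\cdot\|_r$, so $\|\cdot\|_0$ is the supremum norm. For a divergence-free $u\in L^2_tL^\infty_x$, \eqref{e:ad} is well posed in the energy class, and $S_\kappa(t,s)$ is its solution operator. For a scalar $\rho$ we put $D([s,t])=\|\rho(s)\|^2-\|\rho(t)\|^2$. The seminorm
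\[
[f]_r^2=\sum_{k\in\Z^3}\min(1,r^2|k|^2)\,|\hat f_k|^2
\]
increases with $r$, and satisfies $[f]_{2r}\le2[f]_r$ and $[f]_r\le\min(\|f\|,r\|\nabla f\|)$. By \emph{splitting} $f$ at frequency $1/r$, any seminorm bounded by both $A\|f\|$ and $Ar\|\nabla f\|$ is bounded by $2A[f]_r$. For a divergence-free, mean-zero $y$ we put $\BB y=(-\Delta)^{-1}\curl y$ and $\RR y=\nabla\Delta^{-1}y+(\nabla\Delta^{-1}y)^T$. Then $\curl\BB y=\dv\RR y=y$.

\subsection{Paper outline}
Section~\ref{s:blocks} states three propositions, from which Section~\ref{s:main} deduces the theorem. Section~\ref{s:energy} contains two energy estimates. The propositions are proved in Sections~\ref{s:cell}--\ref{s:soft}.

\section{Building blocks for the proof of Theorem \ref{t:main}}\label{s:blocks}

\subsection{Cells and cascades}
Let $u\in L^2(0,T;L^\infty)$ be divergence free. A \emph{chart} on a time interval is a smooth divergence-free field $v$ together with smooth volume-preserving diffeomorphisms $\Phi(\cdot,t)$ such that $(\partial_t+v\cdot\nabla)\Phi=0$ and $|\nabla\Phi-\Id|\le\frac1{10}$. Writing $\rho_\kappa=\tilde\rho\circ\Phi$ turns \eqref{e:ad} into
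\begin{equation}\label{e:chart}
\partial_t\tilde\rho+\tilde u\cdot\nabla\tilde\rho=\kappa\dv(G\nabla\tilde\rho),\qquad
\tilde u\circ\Phi=\nabla\Phi\,(u-v),\quad G\circ\Phi=\nabla\Phi\nabla\Phi^T .
\end{equation}
Here $\dv\tilde u=0$ and $\frac12\le G\le2$. This change of variables is unitary on $L^2$ and changes $[\cdot]_r$ by at most an absolute factor.

The absolute constants $C_0,K_0\ge2$ below are fixed in Section~\ref{s:cell}.

\begin{definition}\label{d:cell}
An interval $I=[t_-,t_+]$ with a chart is a \emph{cell} of \emph{range} $d\le\min(1,|I|)$ and \emph{ratio} $K\ge K_0$ if $|\nabla^2\Phi|\le1/d$ and there is a subinterval $I_0=[t_1,t_2]$, the \emph{kick}, with
\begin{equation}\label{e:cell}
|I_0|\le K^{-25}|I|,\qquad \int_{I_0}\|\tilde u-\sigma\|_0\le dK^{-13},\qquad \int_{I\setminus I_0}\|\tilde u\|_0\le \frac{100\,d}K .
\end{equation}
Here, with indices modulo $3$,
\begin{equation}\label{e:shear}
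\sigma(y,t)=\sum_{i=1}^3a_i(t)\sin(\nu y_{i+1})\,e_i,\qquad \nu=\lceil3K^3/d\rceil,
\end{equation}
where $a_1,a_2,a_3\ge0$ are bounded, have integral $d$, and are supported in three successive subintervals of $I_0$. The cell is \emph{quiet} if the integral of $\|\tilde u\|_0^2$ over the first and last tenths of $I$ is at most $d^2/(K|I|)$. A diffusivity $\kappa$ is \emph{small} for the cell if $\kappa|I|\le d^2/K$.
\end{definition}

\begin{definition}\label{d:cascade}
A \emph{cascade} for $u$ is a sequence of finite partitions of $[0,T]$ into cells, each refining the previous one, along which $\max|I|\to0$ and $\min K\to\infty$. The children of each cell $I$ must satisfy the following.
\begin{itemize}
\item[(C1)] The kick is a union of children. The children $I_-$ and $I_+$ just before and just after it are quiet, with range $d/K$ and ratio in $[C_0K,K^2]$.
\item[(C2)] The first child has range at most $dK^{-13}$.
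\item[(C3)] Every child outside the kick, except the first child and $I_+$, has range at most twice that of its left neighbour.
\end{itemize}
\end{definition}

\subsection{Dissipation in one cell}

\begin{proposition}\label{p:cell}
Let $I$ be a cell of a cascade, let $S=S_\kappa(t_+,t_-)$, and let $\rho_\kappa$ solve \eqref{e:ad}. The following hold with absolute constants.

\emph{(a)} If $I$ is quiet, then for every $\kappa>0$
\begin{gather}
[Sf]_{d/K}+[S^*f]_{d/K}\le K^{-1/5}\|f\|,\label{e:smooth}\\
[\rho_\kappa(t_-)]_d^2\lesssim K\,D(I).\label{e:poin}
\end{gather}

\emph{(b)} If $\kappa$ is small for $I$, then
\begin{gather}
[f]_d^2\simeq\|f\|^2-\|Sf\|^2\simeq\|f\|^2-\|S^*f\|^2,\label{e:b1}\\
D(I_0)+[\rho_\kappa(t_2)]^2_{dK^{-13}}\lesssim K^{-2/5}D(I),\label{e:b2}\\
D(I)\lesssim D([t_-,t_1])+[\rho_\kappa(t_2)]^2_{dK^{-3}}.\label{e:b3}
\end{gather}

\emph{(c)} If $\kappa$ and $\kappa'$ are small for $I$ and $S'=S_{\kappa'}(t_+,t_-)$, then
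\[
|\langle(S-S')f,g\rangle|\lesssim K^{-1/5}[f]_d[g]_d .
\]
\end{proposition}

\subsection{Euler flows with a cascade}

\begin{proposition}\label{p:A}
In case (A), let $\beta<h<1/3$ and $1<b<\min(h/\beta,11/10)$. Let $\theta>0$ be sufficiently small and put $\omega=1-h-43\theta$. There is a weak solution $u$ of \eqref{e:euler} with $\|u-\bar u\|_X\le\varepsilon$ that has a cascade. Each cell satisfies $K=d^{-\theta}$ and $d^\omega\le|I|\le3d^\omega\le1$, and its children have range at least $d^{b^2}$.
\end{proposition}

\begin{proposition}\label{p:B}
In case (B) there is a weak solution $u$ of \eqref{e:euler} with $\|u-\bar u\|_X\le\varepsilon$ that has a cascade.
\end{proposition}

\section{Proof of the main result}\label{s:main}

Take $u$ from Proposition~\ref{p:A} or \ref{p:B}.

\smallskip\noindent\emph{Step 1. The lower bound.}
Given $\tau>0$, choose a partition of the cascade with mesh at most $\tau/2$. Every interval $[s,t]$ of length $\tau$ contains one of its cells, and hence one of finitely many quiet cells $I$. For mean-zero $f$ we have $d\|f\|\le[f]_d$. So \eqref{e:poin} gives, for every $\kappa>0$,
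\begin{equation}\label{e:lower}
\|\rho_\kappa(s)\|^2\le\|\rho_\kappa(t_-)\|^2+D([s,t])\lesssim Kd^{-2}D([s,t]).
\end{equation}

\smallskip\noindent\emph{Step 2. Convergence at the endpoints of cells.}
Suppose that $[0,t]$ is partitioned into cells $I^1,\dots,I^m$ of ratio at least $K_*$, and that $\kappa,\kappa'$ are small for all of them. Let $S_j,S'_j$ be the solution operators across $I^j$. Put $f_j=S'_{j-1}\cdots S_1'f$ and $g_j=S_{j+1}^*\cdots S_m^*g$. Proposition~\ref{p:cell}(c) gives
\[
|\langle(S_\kappa(t,0)-S_{\kappa'}(t,0))f,g\rangle|=\Big|\sum_j\langle(S_j-S_j')f_j,g_j\rangle\Big|\lesssim K_*^{-1/5}\sum_j[f_j]_{d_j}[g_j]_{d_j}.
\]
By \eqref{e:b1}, $[f_j]_{d_j}^2\lesssim\|f_j\|^2-\|f_{j+1}\|^2$ and $[g_j]_{d_j}^2\lesssim\|g_j\|^2-\|g_{j-1}\|^2$. Both sums telescope, so
\begin{equation}\label{e:cauchy}
\|S_\kappa(t,0)-S_{\kappa'}(t,0)\|_{L^2\to L^2}\lesssim K_*^{-1/5},
\end{equation}
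however large $m$ is. Since $\min K\to\infty$, the limit $\rho(t)=\lim_{\kappa\to0}\rho_\kappa(t)$ exists in $L^2$ at every endpoint $t$ of a cell.

\smallskip\noindent\emph{Step 3. The limit has no jumps.}
From now on $D$ refers to $\rho$. The estimates \eqref{e:b2} and \eqref{e:b3} pass to the limit, and every cell also satisfies
\begin{equation}\label{e:lim}
D(I)\simeq[\rho(t_-)]_d^2,\qquad [\rho(t_+)]_d\lesssim[\rho(t_-)]_d,\qquad [\rho(t_-)]_{d/K}^2\lesssim D([t_-,t_1]).
\end{equation}
The first relation is \eqref{e:b1}, and the second is \eqref{e:disp} in the chart of $I$. For the third, apply the first to $I_-$, and apply \eqref{e:back} with $r=d/K$ between $t_-$ and the start of $I_-$.

We claim that the maximum of $D(I)$ over the $n$-th partition tends to $0$. Otherwise K\"onig's lemma gives nested cells $I^n$, each a child of the previous one, with $D(I^n)\downarrow D_*>0$. Write $d_n,K_n$ for their parameters, and let $n$ be large.

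By \eqref{e:b2}, $I^{n+1}$ does not lie in the kick of $I^n$. Nor is it a child covered by (C3). Indeed, for its left neighbour $I'$ the first two relations in \eqref{e:lim} would give
\[
D(I^{n+1})\lesssim D(I')\le D(I^n)-D(I^{n+1})\to0 .
\]
So $I^{n+1}$ is the first child or $I^n_+$, and likewise at the next step.

Suppose that $I^{n+1}=I^n_+$. If $I^{n+2}$ is its first child, then (C2), \eqref{e:lim} and \eqref{e:b2} give $D(I^{n+2})\lesssim K_n^{-2/5}D(I^n)$, which is impossible. If $I^{n+2}=I^{n+1}_+$, we use $d_nK_n^{-3}\le d_{n+1}/K_{n+1}$. Then \eqref{e:b3} for $I^n$ and the third relation in \eqref{e:lim} for $I^{n+1}$ give $D(I^n)\lesssim D(I^n)-D(I^{n+2})\to0$, which is impossible too.

Hence the $I^n$ eventually share their left endpoint $t_-$. Then $D(I^n)\lesssim[\rho(t_-)]_{d_n}^2\to0$, because $d_n\le|I^n|\to0$. This contradiction proves the claim.

\smallskip\noindent\emph{Step 4. Uniform convergence.}
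Let $t$ lie in a cell $I$ for which $\kappa,\kappa'$ are small. By \eqref{e:disp} in the chart of $I$,
\[
\|\rho_\kappa(t)-\rho_{\kappa'}(t)\|\le\|\rho_\kappa(t_-)-\rho_{\kappa'}(t_-)\|+C[\rho_\kappa(t_-)]_d .
\]
As $\kappa,\kappa'\to0$, the right side tends to at most $CD(I)^{1/2}$. By Step 3 the family $\rho_\kappa$ is Cauchy in $C([0,T];L^2)$. We may pass to the limit in \eqref{e:ad}, \eqref{e:energy} and \eqref{e:lower}, which proves (i) and (ii).

\smallskip\noindent\emph{Step 5. Rates in case (A).}
Let $t-s=\tau$. Follow nested cells containing the midpoint of $[s,t]$, and stop at the first one of length at most $\tau/2$. Its range is at least $c\tau^{b^2/\omega}$. Applying \eqref{e:lower} to its child $I_-$ gives $c_\tau\ge c\,\tau^{(2+\theta)(1+\theta)b^2/\omega}$. This exponent tends to $2/(1-\beta)$ as $h\downarrow\beta$, $b\downarrow1$ and $\theta\downarrow0$.

Finally, for $\kappa$ close to $0$, partition $[0,T]$ into the maximal cells of range at most $\kappa^{1/4}$. Their ranges are at least $\kappa^{b^2/4}$, so every $\kappa'\le\kappa$ is small for them. Then \eqref{e:cauchy} gives the rate $\kappa^{\theta/20}$. \qed

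\section{Energy estimates}\label{s:energy}

Consider \eqref{e:chart} on an interval $I$, with solution operator $S$ and $\frac12\le G\le2$. The adjoint $S^*$ is the solution operator of an equation of the same form, so everything below applies to it too. The quantity $\DD(f)=(\|f\|^2-\|Sf\|^2)^{1/2}$ is a seminorm. Since $0\le1-S^*S\le1$,
\begin{equation}\label{e:SS}
\|f-S^*Sf\|\le\DD(f).
\end{equation}

\begin{lemma}\label{l:pert}
Let $\sigma\in L^\infty_tW^{1,\infty}_x$ be divergence free, and suppose that its flow maps between any two times in $I$ are $H$-Lipschitz. Let $U$ be transport by $\sigma$ across $I$. Then
\[
\|Sf-Uf\|+\DD(f)\lesssim[f]_\ell,\qquad \ell=H\Big(\int_I\|\tilde u-\sigma\|_0+\sqrt{\kappa|I|}\Big).
\]
In particular, if $\int_I\|\tilde u\|_0+\sqrt{\kappa|I|}\lesssim r$, then
\begin{gather}
\|Sf-f\|+\DD(f)+[Sf]_r\lesssim[f]_r,\label{e:disp}\\
[f]_r\lesssim[Sf]_r+\DD(f).\label{e:back}
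\end{gather}
\end{lemma}

\begin{proof}
By splitting, it suffices to obtain the bound $\ell\|\nabla f\|$. Let $\varphi$ be the transport of $f$ by $\sigma$, so that $\|\nabla\varphi\|\le H\|\nabla f\|$. The difference $g=\tilde\rho-\varphi$ vanishes initially, and
\[
\tfrac12\tfrac d{dt}\|g\|^2+\kappa\langle G\nabla g,\nabla g\rangle=-\langle(\tilde u-\sigma)\cdot\nabla\varphi,g\rangle-\kappa\langle G\nabla\varphi,\nabla g\rangle .
\]
Young's inequality gives $\sup_t\|g\|^2+\kappa\int\|\nabla g\|^2\lesssim\ell^2\|\nabla f\|^2$. The same bound holds for $\kappa\int\|\nabla\varphi\|^2$, and hence for $\DD(f)^2$. Taking $\sigma=0$ gives \eqref{e:disp}. Then \eqref{e:back} follows from \eqref{e:SS} and from \eqref{e:disp} for $S^*$.
\end{proof}

\begin{lemma}\label{l:H1}
If $\int_I\|\tilde u\|_0^2\le\kappa$ and $\kappa|I|\,\|\nabla G\|_0^2\lesssim1$, then $\kappa|I|\,\|\nabla Sf\|^2\lesssim\|f\|^2$.
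\end{lemma}

\begin{proof}
Testing with $-\Delta\tilde\rho$ gives $\frac d{dt}\|\nabla\tilde\rho\|^2\lesssim(\kappa^{-1}\|\tilde u\|_0^2+\kappa\|\nabla G\|_0^2)\|\nabla\tilde\rho\|^2$. Hence $\|\nabla Sf\|\lesssim\|\nabla\tilde\rho(t)\|$ for almost every $t\in I$. Square, integrate in $t$, and use the energy identity.
\end{proof}

\section{Dissipation in one cell -- Proof of Proposition \ref{p:cell}}\label{s:cell}

We work in the chart of $I$. Note that $\int_I\|\tilde u\|_0\lesssim d$ and $|\nabla G|\lesssim1/d$. Implicit constants do not depend on $C_0$ or $K_0$.

\smallskip\noindent\emph{Step 1. Large diffusivity.}
Let $I$ be quiet and $\kappa|I|>d^2/K$. Put $\tau=d^2/(10K\kappa)<|I|/10$. Lemma~\ref{l:H1} applies on the last $\tau$ units of time and gives $\|\nabla Sf\|\lesssim K^{1/2}d^{-1}\|f\|$. Hence $[Sf]_{d/K}\lesssim K^{-1/2}\|f\|$. The first $\tau$ units give the same bound for $S^*$. So \eqref{e:smooth} holds if $K_0$ is large.

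Moreover, $\|\nabla\tilde\rho(t)\|^2\lesssim D(I)/(\kappa\tau)$ for some $t\in[t_-,t_-+\tau]$. Then \eqref{e:back} on $[t_-,t]$ with $r=d$ gives \eqref{e:poin}.

\smallskip\noindent\emph{Step 2. The kick.}
Let $U$ be transport by $\sigma$ across $I_0$. Let $P$ be the projection onto the frequencies $|k|\le K^3/d$, and let $Q=1-P$. The flow of $\sigma$ across $I_0$ moves $y$ by
\[
d\,\big(\sin\nu y_2,\ \sin\nu y_3,\ \sin(\nu y_1+\nu d\sin\nu y_2)\big).
\]
This displacement is $2\pi/\nu$-periodic, so $U^*$ couples only frequencies that differ by an element of $\nu\Z^3$. Since $\nu>2K^3/d$, averaging first in $y_1$ and then in $y_2,y_3$ gives
\[
PU^*P=PUP=MP .
\]
Here $M$ is the Fourier multiplier $\prod_iJ_0(dk_i)$, and $J_0(x)=\frac1{2\pi}\int_0^{2\pi}e^{ix\sin\xi}d\xi$ is the Bessel function. It is real, with $|J_0(x)|\lesssim(1+|x|)^{-1/2}$ and $1-J_0(x)^2\simeq\min(1,x^2)$. As $U$ is unitary, it follows that
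\begin{equation}\label{e:M}
\|QUPf\|^2=\|Pf\|^2-\|MPf\|^2\simeq[Pf]_d^2,\qquad [Mf]_r\lesssim(r/d)^{1/2}[f]_d\quad(r\le d).
\end{equation}
All flow maps of $\sigma$ have Lipschitz constant at most $(1+d\nu)^3\lesssim K^9$.

\smallskip\noindent\emph{Step 3. Small diffusivity.}
Suppose that $\kappa$ is small for $I$ and that \eqref{e:smooth} holds for $I_\pm$. Write $S=S_+S_0S_-$, where the factors act after, during and before the kick. Put
\[
L=dK^{-1/2},\qquad \delta=(C_0K)^{-1/5}+K^{-1/4},\qquad f_1=S_-f,\qquad f_2=S_0f_1 .
\]
By Lemma~\ref{l:pert} and \eqref{e:cell}, the solution operator of any subinterval of $I$ is bounded for $[\cdot]_d$, and
\begin{equation}\label{e:three}
\|S_\pm g-g\|\lesssim[g]_L,\qquad \|S_0g-Ug\|+(\|g\|^2-\|S_0g\|^2)^{1/2}\lesssim[g]_{dK^{-4}} .
\end{equation}
The same bounds hold for adjoints and for subintervals. Next,
\begin{equation}\label{e:Q}
\|QS_-g\|+\|QS_+^*g\|\lesssim\delta[g]_d .
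\end{equation}
Indeed, the last factors of $S_-$ and $S_+^*$ belong to $I_-$ and $I_+$. For these cells the range divided by the ratio is at least $dK^{-3}$, so \eqref{e:smooth} bounds the left side by $C\delta\|g\|$. By \eqref{e:three} it is also at most $CL\|\nabla g\|$. Splitting gives \eqref{e:Q}, and in particular $\|S_+Q\|\lesssim\delta$.

Since $d\|\nabla Pf_1\|\le K^3[f_1]_d$, applying \eqref{e:three} to $Pf_1$ and \eqref{e:Q} to $f$ gives
\begin{equation}\label{e:f2}
\|f_2-UPf_1\|+(\|f_1\|^2-\|f_2\|^2)^{1/2}\lesssim\delta[f]_d .
\end{equation}
Now $UPf_1=Mf_1-MQf_1+QUPf_1$, and $\|QUPf_1\|\lesssim[f]_d$. Therefore $\|Sf-S_+MS_-f\|\lesssim\delta[f]_d$.

By \eqref{e:three} and \eqref{e:M}, $\|(S_+-1)Mg\|+\|(S_-^*-1)Mg\|\lesssim K^{-1/4}[g]_d$. By duality, $M(S_--1)$ has norm $\lesssim K^{-1/4}$. Also $\|M(S_--1)g\|\lesssim L\|\nabla g\|$, so splitting gives $\|M(S_--1)f\|\lesssim\delta[f]_d$.

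Everything in this step is symmetric under time reversal. We conclude that
\begin{equation}\label{e:model}
\|Sf-Mf\|+\|S^*f-Mf\|\lesssim\delta[f]_d .
\end{equation}
With \eqref{e:M}, this bounds the left side of \eqref{e:smooth} by $C(\delta+K^{-1/2})\|f\|$. We fix $C_0$ and then $K_0$ so large that this is at most $K^{-1/5}\|f\|$, and that terms $C\delta[f]_d$ can be absorbed below.

If $I$ is quiet and $d\le\kappa$, then Step 1 applies, because $|I|\ge d$. The cells $I_\pm$ have range at most $d/2$. So induction on $\lceil\log_2(d/\kappa)\rceil$ proves \eqref{e:smooth} for all quiet cells. Consequently the hypothesis on $I_\pm$ in this step always holds.

\smallskip\noindent\emph{Step 4. Proof of (b).}
Let $f=\tilde\rho(t_-)$. By \eqref{e:M}, \eqref{e:Q} and \eqref{e:f2},
\[
[f_1]_d\lesssim\|QUPf_1\|+\|Qf_1\|\lesssim\|Qf_2\|+\delta[f]_d .
\]
Combining this with \eqref{e:back} for $S_-$, and absorbing the last term, we get
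\begin{equation}\label{e:key}
[f]_d\lesssim D([t_-,t_1])^{1/2}+\|Qf_2\| .
\end{equation}
By \eqref{e:SS} for $S_+$ and by \eqref{e:Q},
\[
\|Qf_2\|\le\|QS_+^*Sf\|+D(I)^{1/2}\lesssim\delta[f]_d+D(I)^{1/2}.
\]
Hence $[f]_d^2\lesssim D(I)$. The reverse inequality is \eqref{e:disp}, and $S^*$ is treated in the same way. This proves \eqref{e:b1}, and also \eqref{e:poin} for small $\kappa$.

Estimate \eqref{e:b3} follows from \eqref{e:key}, since $\|Qf_2\|\le[f_2]_{dK^{-3}}$. Estimate \eqref{e:b2} follows from \eqref{e:f2} and $dK^{-13}\|\nabla UPf_1\|\lesssim K^{-1}[f]_d$.

\smallskip\noindent\emph{Step 5. Proof of (c).}
Split $f$ and $g$ at frequency $1/d$. By \eqref{e:model} for $\kappa$ and $\kappa'$, every term that involves a high-frequency part is at most $C\delta[f]_d[g]_d$. It remains to show that $|\langle(S-S')f,g\rangle|\lesssim Ld\|\nabla f\|\|\nabla g\|$.

Let $g(t)$ and $g'(t)$ solve the two adjoint equations backwards from $g$. Then
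\[
\langle f,g\rangle-\langle Sf,g\rangle=\int_I\langle\tilde u\cdot\nabla f,g(t)\rangle+\kappa\langle G\nabla f,\nabla g(t)\rangle\,dt ,
\]
and likewise for $S'$. By \eqref{e:disp}, $\kappa\int\|\nabla g(t)\|^2\lesssim d^2\|\nabla g\|^2$. As $\kappa|I|\le L^2$, the diffusive terms obey the required bound.

The difference of the drift terms is at most $\|\nabla f\|\int_I\|\tilde u\|_0\|g(t)-g'(t)\|\,dt$. Outside the kick, $\int\|\tilde u\|_0\lesssim L$ and $\|g(t)-g'(t)\|\lesssim d\|\nabla g\|$. Inside it, $\int\|\tilde u\|_0\lesssim d$, and by \eqref{e:three} both $g(t)$ and $g'(t)$ lie within $CL\|\nabla g\|$ of the backward transport of $g$ by $\sigma$. This proves (c). \qed

\section{Construction of the vector field -- Proof of Proposition \ref{p:A}}\label{s:A}

\subsection{Preliminaries}
We say that $V$ \emph{has stress} $R$ if $V$ is smooth, divergence free and of zero mean, and $\partial_tV+\dv(V\otimes V)+\nabla p=\dv R$ for some $p$. The matrix $R$ need not be symmetric. A \emph{solution} is a field with stress $0$. We write $D_v=\partial_t+v\cdot\nabla$.

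We use the following known facts, in which $0<\alpha<1$. For (F1)--(F3) see \cite[Proposition 3.1 and Appendices B--D]{BDSV}, and for (F4) see \cite[Section 2]{DS}.
\begin{itemize}
\item[(F1)] A smooth datum $v_0$ has a unique solution for $|t|\le c_\alpha/\|v_0\|_{1+\alpha}$. It satisfies $\|v(t)\|_{n+\alpha}\le C_{n,\alpha}\|v_0\|_{n+\alpha}$ for $n\ge1$.
\item[(F2)] A smooth homogeneous multiplier $\mathsf T$ of order zero is bounded on $C^{n+\alpha}$, and
$\|[\mathsf T,v\cdot\nabla]f\|_{n+\alpha}\lesssim\|v\|_{1+\alpha}\|f\|_{n+\alpha}+\|v\|_{n+1+\alpha}\|f\|_\alpha$.
\item[(F3)] If $|t|\|v\|_1\le1$, then $\|f(t)\|_\alpha\lesssim\|f(0)\|_\alpha+|\int_0^t\|D_vf\|_\alpha|$. The inverse flow of $v$, defined by $D_v\Phi=0$ and $\Phi(x,0)=x$, satisfies $\|\nabla\Phi-\Id\|_n\lesssim|t|\|v\|_{n+1}$.
\item[(F4)] For $k$ in a finite subset of $\Z^3\setminus\{0\}$ there are smooth functions $\psi_k$ on $\T^3$, with disjoint supports, such that $k\cdot\nabla\psi_k=0$ and both $\psi_k$ and $\psi_k^2-1$ have zero mean. There are smooth $\gamma_k$ with $B=\sum_k\gamma_k(B)^2k\otimes k$ for all symmetric $B$ with $|B-\Id|\le\frac12$.
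\end{itemize}
We write $\psi_kk=\curl Z_k$ and $(\psi_k^2-1)k=\curl Z_k'$. The symbol $*$ denotes a bilinear expression with constant coefficients. For divergence-free $v$, volume-preserving $\Phi$ and an integer $\mu$, we have
\begin{gather}
\curl z\cdot\nabla f=\dv(z\times\nabla f),\qquad D_v\curl z=\curl D_vz+\dv(z*\nabla v),\label{e:id1}\\
(\nabla\Phi)^{-1}(\curl Z)(\mu\Phi)=\mu^{-1}\curl\big(\nabla\Phi^TZ(\mu\Phi)\big).\label{e:id2}
\end{gather}
A curl is the divergence of an antisymmetric matrix of the same size as its potential.

Put $\eta=\theta/2$, and assume that $1+150\theta/h\le b$. All scales below are at least a fixed power of a parameter $\Lambda_0$, and all statements hold once $\Lambda_0$ is large.

We write $f=\OO_\mu(A)$ if $\|f(t)\|_n\le C_{n,\epsilon}A\mu^{n+\epsilon}$ for all $n\ge0$, $\epsilon>0$ and $t$. The constants must not depend on $\Lambda_0$ or on the stage of the construction, and $A$ always lies between two fixed powers of $\mu$. These classes behave in the obvious way under products and derivatives, and by (F2) they are preserved by multipliers of order zero. By interpolation, if $f=\OO_\mu(\mu^C)$, then $f=\OO_\mu(A)$ as soon as the bound for $n=0$ holds.

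A solution \emph{has scale} $\lambda$ if $\|\nabla v(t)\|_n\le C_n\lambda^{1-h-\eta+n}$ for all $n$ and $t$. It then has every larger scale too. The fixed constants $C_n$ are those produced by the next lemma, enlarged so that $\bar u$ has scale $1$.

\begin{lemma}\label{l:restart}
Let $V_0$ be divergence free with zero mean, and let $\nabla V_0=\OO_\mu(\lambda^{1-h-3\eta})$ with $\mu\le\lambda^{1-\eta}$. For any $t_0$ there is a solution $v$ of scale $\lambda$ on $|t-t_0|\le4\lambda^{h-1}$ with $\|v(t_0)-V_0\|_1\le\lambda^{-4}$.
\end{lemma}

\begin{proof}
Let $v(t_0)$ be a smooth Fourier truncation of $V_0$ at frequency $\lambda$. The error is smaller than any power of $\lambda^{-1}$. Since $\|\nabla V_0\|_0\le\lambda^{1-h-2\eta}$, Bernstein's inequality gives $\|v(t_0)\|_{n+1+\eta}\le C_n'\lambda^{1-h-\eta+n}$, with $C_n'$ depending only on $n$ and $\eta$. Apply (F1) with $\alpha=\eta$.
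\end{proof}

\begin{lemma}\label{l:stab}
On an interval of length at most $4\lambda^{h-1}$, let $v$ be a solution of scale $\lambda$, and let $V$ have stress $R$ with $\nabla V=\OO_\lambda(\lambda^{1-h-\eta})$. Put $z=\BB(V-v)$. If $R=\OO_\lambda(A\lambda^{1-h})$, and $z=\OO_\lambda(A)$ at one time, then $z=\OO_\lambda(A)$ and $D_vz=\OO_\lambda(A\lambda^{1-h})$ throughout.
\end{lemma}

\begin{proof}
The difference $y=\curl z$ solves $D_vy+y\cdot\nabla V+\nabla p=\dv R$. By \eqref{e:id1} and $\dv z=0$,
\[
\curl D_vz=\dv(z*\nabla v+z*\nabla V+R)-\nabla p,\qquad \dv D_vz=\dv(z\cdot\nabla v).
\]
As $D_vz$ has zero mean, it is the image of $(z\otimes\nabla v,z\otimes\nabla V,R)$ under a multiplier of order zero. Thus $\|D_vz\|_\alpha\lesssim\lambda^{1-h}\|z\|_\alpha+\|R\|_\alpha$ for every $\alpha<\eta$. By (F3), Gr\"onwall's inequality and interpolation, $z=\OO_\lambda(A)$. The bound on $D_vz$ follows from its representation.
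\end{proof}

\subsection{Gaps and junctions}
A \emph{gap} of scale $\Lambda$ is an interval of length between $\Lambda^{-\omega}$ and $2\Lambda^{-\omega}$, together with a solution $v$ of scale $\Lambda^{1-120\theta}$. Its \emph{field} is $v$.

A \emph{junction} of scale $\lambda$ is an interval of length $\lambda^{h-1}$, together with two solutions $v^\pm$ of scale $\lambda$ such that
\[
\|\BB(v^+-v^-)\|_0\le\lambda^{-1-h-\eta}.
\]
Put $y=v^+-v^-$. By interpolation $\BB y=\OO_\lambda(\lambda^{-1-h-\eta})$, so $\|y\|_0\le\lambda^{-h}$. Let $\chi(t)$ be a rescaled fixed cutoff that rises from $0$ to $1$ in the middle third of the interval. The \emph{field} of the junction and its stress are
\begin{equation}\label{e:glue}
\bar v=v^-+\chi y,\qquad \bar R=\chi'\RR y-\chi(1-\chi)\,y\otimes y .
\end{equation}
Lemma~\ref{l:stab}, \eqref{e:id1}, and (F2) applied to $\RR\curl$ give
\begin{equation}\label{e:Rbar}
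\bar R=\OO_\lambda(\lambda^{-2h-\eta}),\qquad D_{\bar v}\bar R=\OO_\lambda(\lambda^{1-3h-\eta}).
\end{equation}

A \emph{chain} is a finite partition of an interval into gaps and junctions, called \emph{links}, in which neighbours carry the same solution at their common endpoint. Its field is smooth.

\begin{lemma}\label{l:sample}
Let $\lambda^{1/2}\le\lambda_*\le\lambda/10$ and $\Lambda^{1-120\theta}\ge\lambda_*$. Put $\tau_*=\lambda_*^{h-1}$. Let $V$ have stress $R$ on $[t',t'']$, where $t''-t'\ge10\tau_*$, and suppose that
\begin{equation}\label{e:sample}
\mu\le\lambda_*^{1-\eta},\qquad \nabla V=\OO_\mu(\lambda_*^{1-h-3\eta}),\qquad R=\OO_\mu(\lambda_*^{1-h}\lambda^{-1-h-2\eta}).
\end{equation}
Let $v',v''$ be solutions of scale $\lambda_*$ on the first and last $2\tau_*$ units of time, within $\lambda^{-2}$ of $V$ in $C^1$ at $t'$ and $t''$ respectively. Then there is a chain on $[t',t'']$ from $v'$ to $v''$ whose field is within $\lambda^{-h}$ of $V$ in $C^0$. Its gaps have scale $\Lambda$, its junctions have scale $\lambda$, and each junction lies between two gaps.
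\end{lemma}

\begin{proof}
Choose times $t'=s_0<\dots<s_m=t''$ with steps between $\tau_*$ and $2\tau_*$. Put $v_0=v'$ and $v_m=v''$. For the other $j$, let $v_j$ come from Lemma~\ref{l:restart} at scale $\lambda_*$ with datum $V(s_j)$. By Lemma~\ref{l:stab}, $\BB(V-v_j)=\OO_{\lambda_*}(\lambda^{-1-h-2\eta})$ on the steps adjacent to $s_j$.

So $v_j$ and $v_{j+1}$ form a junction of scale $\lambda$ in the middle of $[s_j,s_{j+1}]$. The remaining intervals have length at least $\tau_*/4\ge\Lambda^{-\omega}$, and we cut them into gaps.
\end{proof}

\subsection{Refining a junction}\label{ss:junction}
Consider a junction of scale $\lambda$. Let $\Phi$ be the inverse flow of $\bar v$ from its left endpoint, so that $\nabla\Phi-\Id=\OO_\lambda(\lambda^{-\eta})$. Let $\vartheta(t)$ be a rescaled fixed cutoff that equals $1$ on the middle third and vanishes near the endpoints. Put
\begin{gather*}
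W=\lambda^{-h-\eta/3},\qquad \mu=\lceil\lambda^{1+\frac23(b-1)}\rceil,\qquad \xi_k=(\nabla\Phi)^{-1}k,\\
A_k=W\vartheta\,\gamma_k\big(\nabla\Phi(\Id-W^{-2}\bar R)\nabla\Phi^T\big),\qquad
\zeta=\mu^{-1}\sum_kA_k\nabla\Phi^TZ_k(\mu\Phi),\qquad w=\curl\zeta .
\end{gather*}
By \eqref{e:Rbar}, $A_k=\OO_\lambda(W)$ and $D_{\bar v}A_k=\OO_\lambda(W\lambda^{1-h})$. By (F4), $\sum A_k^2\xi_k\otimes\xi_k=\vartheta^2W^2\Id-\bar R$. By \eqref{e:id2},
\[
w=w_o+\OO_\mu(W\lambda/\mu),\qquad w_o=\sum_kA_k\psi_k(\mu\Phi)\xi_k .
\]

We compute the stress of $V=\bar v+w$. Since $D_{\bar v}\Phi=0$, \eqref{e:id1} gives
\[
D_{\bar v}w+w\cdot\nabla\bar v=\dv\OO_\mu(W\lambda^{1-h}/\mu).
\]
The fields $\xi_k$ and $(\psi_k^2-1)(\mu\Phi)\xi_k$ are divergence free, and the $\psi_k$ have disjoint supports. Hence
\begin{equation}\label{e:osc}
\dv(w_o\otimes w_o+\bar R)=\sum_k\big[(\psi_k^2-1)(\mu\Phi)\xi_k\big]\cdot\nabla(A_k^2\xi_k)=\dv\OO_\mu(W^2\lambda/\mu),
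\end{equation}
where the last step uses \eqref{e:id2} for $Z_k'$ and then \eqref{e:id1}. Finally, $w\otimes w-w_o\otimes w_o=\OO_\mu(W^2\lambda/\mu)$. So $V$ has a stress $R$ with
\[
R=\OO_\mu(\lambda^{1-2h}/\mu),\qquad \nabla V=\OO_\mu(\lambda^{-h}\mu).
\]

Apply Lemma~\ref{l:sample} with $v'=v^-$, $v''=v^+$, junction scale $\lambda^b$, gap scale $\Lambda=\lambda^{b/(1+\theta)}$ and $\lambda_*=\Lambda^{1-120\theta}$. For $\theta=0$, the exponents of $\lambda$ in \eqref{e:sample} compare as
\[
1+\tfrac23(b-1)<b,\qquad 1-h+\tfrac23(b-1)<b(1-h),\qquad -2h-\tfrac23(b-1)<-2hb .
\]
These inequalities hold because $h<1/3$. They are strict, so \eqref{e:sample} holds for small $\theta$. The resulting chain is the \emph{refinement} of the junction.

\subsection{Refining a gap}\label{ss:gap}
Consider a gap $I$ of scale $\Lambda$ with solution $v$. Put $d=1/\Lambda$, $K=\Lambda^\theta$ and
\[
A=\Lambda^{-h}K^{-17},\qquad \lambda_1=\Lambda K^{14},\qquad \lambda_2=\Lambda K^{31/h},\qquad \Lambda_3=\Lambda K^{150/h}.
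\]
All these scales are at most $\Lambda^b\le\Lambda^2$, so their $\eta$-th powers are at most $K$. We have $|I|\simeq\Lambda^{h-1}K^{43}$ and $\nabla v=\OO_\Lambda(\Lambda^{1-h}K^{-80})$. So the inverse flow $\Phi$ of $v$ from $t_-$ satisfies $\nabla\Phi-\Id=\OO_\Lambda(K^{-37})$.

\smallskip\noindent\emph{The kick.}
In the middle of $I$ place three successive intervals of length $d/A=\Lambda^{h-1}K^{17}$, each flanked by two intervals of length $\lambda_1^{h-1}$. Their union $I_0$ satisfies $|I_0|\le K^{-25}|I|$. Let $a_i$ be $A$ times the indicator function of the $i$-th long interval.

On that interval put $\xi=(\nabla\Phi)^{-1}e_i$, $w=A\sin(\nu\Phi_{i+1})\xi$ and $V=v+w$. In the chart $(v,\Phi)$, the field $w$ is the shear \eqref{e:shear}. By \eqref{e:id2} it is the curl of a field $\OO_\nu(A/\nu)$. As in Section~\ref{ss:junction},
\[
D_vw+w\cdot\nabla v=\dv\OO_\nu(A\nu^{-1}\Lambda^{1-h}K^{-80}).
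\]
Moreover,
\[
w\cdot\nabla w=\tfrac12A^2\dv(\xi\otimes\xi-e_i\otimes e_i)-\tfrac12A^2\cos(2\nu\Phi_{i+1})\,\xi\cdot\nabla\xi=\dv\OO_\nu(A^2K^{-37}),
\]
where the cosine term is treated as in \eqref{e:osc}. So $V$ has a stress $R$ with
\[
R=\OO_\nu(\Lambda^{-2h}K^{-71}),\qquad \nabla V=\OO_\nu(\Lambda^{1-h}).
\]

Apply Lemma~\ref{l:restart} at scale $\lambda_1$ to $V$ at the two ends of the long interval, and call the solutions $v'$ and $v''$. We have $A/\nu\le\Lambda^{-1-h}K^{-20}$, while $\lambda_1^{-1-h-\eta}\ge\Lambda^{-1-h}K^{-59/3}$. So by Lemma~\ref{l:stab} the two flanking intervals are junctions of scale $\lambda_1$, from $v$ to $v'$ and from $v''$ to $v$.

On the long interval apply Lemma~\ref{l:sample} with junction scale $\lambda_2$, gap scale $\Lambda_3$, $\lambda_*=\lambda_2/K$ and $\mu=\nu$. Its hypotheses hold because
\[
\lambda_*\ge\Lambda K^{92},\qquad \Lambda_3^{1-120\theta}\ge\Lambda_3K^{-240}\ge\lambda_*,\qquad \lambda_*^{1-h}\lambda_2^{-1-h-2\eta}\ge\Lambda^{-2h}K^{-65}.
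\]

\smallskip\noindent\emph{The rest of the gap.}
All remaining links are gaps that carry $v$. Just after $I_0$ put one of scale $\Lambda K$. Going backwards in time from $I_0$, put one of scale $2^j\Lambda K$ for each $j=0,1,\dots$ with $2^j\Lambda K\le\Lambda_3$. These gaps have total length $\lesssim(\Lambda K)^{-\omega}\ll|I|$. Cut the two intervals that remain into gaps of scale $\Lambda_3$. The resulting chain is the \emph{refinement} of the gap.

\subsection{Conclusion}
Start with gaps of scale $\Lambda_0$ that carry $\bar u$, and refine all links repeatedly. Let $u_n$ be the field of the $n$-th chain. A link of scale $\lambda$ is refined into links with scales in $[\lambda^{1+\theta},\lambda^b]$. On it,
\[
\|u_{n+1}-u_n\|_0\le\lambda^{-h},\qquad \|u_{n+1}-u_n\|_1\lesssim\lambda^{b(1-h)},\qquad\text{so}\qquad \|u_{n+1}-u_n\|_\beta\lesssim\lambda^{b\beta-h}.
\]
Therefore $u_n\to u$ in $L^\infty_tC^\beta_x$, and $\|u-\bar u\|_{L^\infty C^\beta}\to0$ as $\Lambda_0\to\infty$. By \eqref{e:Rbar} the stresses tend to zero uniformly, so $u$ solves \eqref{e:euler}.

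By (F2), $\partial_t(u-\bar u)=\dv F$ with $\|F\|_\beta\lesssim\|u-\bar u\|_\beta$. Mollifying in space at scale $|t-s|$ gives $\|(u-\bar u)(t)-(u-\bar u)(s)\|_0\lesssim|t-s|^\beta\|u-\bar u\|_{L^\infty C^\beta}$. Thus $\|u-\bar u\|_X\le\varepsilon$ for large $\Lambda_0$.

\smallskip\noindent\emph{Every gap is a quiet cell.}
On a link of scale $\lambda$ in the $n$-th chain, $\|u_N-u_n\|_0\le2\lambda^{-h}$ for all $N\ge n$. Hence, for a gap in the $n$-th chain and $N>n$,
\[
\int_{I_0}\|u_N-v-w\|_0\lesssim\lambda_1^{-1}+(d/A)\lambda_2^{-h}\lesssim dK^{-14},
\]
where $w=0$ on the flanking intervals. On the gaps of scale $\Lambda_3$ outside $I_0$ we have $\|u_N-v\|_0\le2\Lambda^{-h}K^{-150}$.

We claim that $\int_I\|u_N-v\|_0\le4d$, and argue by induction on $N-n$. The other gaps outside $I_0$ have ranges that sum to at most $3d/K$. So the integral over $I\setminus I_0$ is at most $13d/K$. Since $\int\|w\|_0\le\frac{10}3d$, the claim follows.

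Letting $N\to\infty$ gives \eqref{e:cell}. The gap is quiet because its first and last tenths are covered by gaps of scale $\Lambda_3$.

\smallskip\noindent\emph{The cascade.}
In the refinement of a junction, each new junction has scale $\Lambda K$, where $\Lambda$ is the scale of the new gaps. We merge it with the preceding gap. On the junction, $\int\|u-v\|_0\le3d/K$. So the union is again a cell, with the same chart, range, ratio and kick as the gap.

The cells are these unions and all unmerged gaps. To obtain the children of a cell, refine its gap. Then refine once every junction present, including the merged one, and merge in these refinements as above.

Conditions (C1) and (C2) hold by construction, since $I_\pm$ have ratio $K^{1+\theta}$. For (C3), the ranges at most double from one child to the next before $I_0$, and they do not increase from $I_+$ on. Here we use that the children coming from the merged junction have range $\Lambda^{-b}\le1/\Lambda_3$. All children have range between $d^{b^2}$ and $d^{1+\theta}$, so $\max|I|\to0$ and $\min K\to\infty$. \qed

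\section{The intermittent construction -- Proof of Proposition \ref{p:B}}\label{s:soft}

Fix $0<\alpha\le1/10$ with $\beta(\frac12+\alpha)<\frac1p-\frac12$. The exponents $\theta,\gamma>0$ will be small, and all ranges will be sufficiently small. To a range $d$ we attach the ratio $K=d^{-\theta}$.

A \emph{packet} of range $d$ is an interval $I$ with $|I|\ge\sqrt d$, together with a solution $v$ and a field $V$ with stress $R$, such that
\begin{equation}\label{e:packet}
\|v\|_2\le K,\qquad |I|\|v\|_2\le c_1,\qquad \int_I\|V-v\|_0\le d/K,\qquad\int_I\|R\|_\alpha\le d^{1/3}.
\end{equation}
We also require that $V=v$ and $R=0$ outside a final subinterval $J$, possibly empty, with $|J|\le|I|/20$, and that $R=0$ near the endpoints of $J$. The absolute constant $c_1$ is chosen so that, by (F3), the inverse flow $\Phi$ of $v$ is a chart with $|\nabla^2\Phi|\le1$.

\begin{lemma}\label{l:soft}
Let $V$ have stress $R$ on an interval, with $R=0$ near its endpoints, and let $\delta>0$. There is $m$ such that, for every sufficiently small $d$, the interval can be cut into $m$ packets of range $d$. Their fields form a smooth field $V'$, equal to $V$ near the endpoints, and
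\[
\|V'-V\|_{L^pC^\beta}+\|V'-V\|_{L^1C^0}\le\delta,\qquad \|V'-V\|_{L^2C^0}^2\lesssim\int\|R\|_\alpha+\delta .
\]
\end{lemma}

\begin{proof}
Take equally spaced times $s_0<\dots<s_m$, and let $v_j$ be the solution with $v_j(s_j)=V(s_j)$. For large $m$, $v_j=V+O(1/m)$ in $C^4$ on the adjacent steps, and $v_0,v_{m-1}$ coincide with $V$ on the first and last steps. Let $\mathbb P$ be the Leray projection. The jumps $y_j=(v_{j+1}-v_j)(s_{j+1})$ equal $\int_{s_j}^{s_{j+1}}\mathbb P\dv R+O(m^{-2})$ in $C^1$. By (F2),
\begin{equation}\label{e:jumps}
\sum_j\|\RR y_j\|_0\lesssim\int\|R\|_\alpha+O(1/m).
\end{equation}
Fix $m$ large. We remove each jump on $J=[s_{j+1}-\tau,s_{j+1}]$ and let $\tau\to0$.

Let $g=\tau^{-1/2}g_0((t-s_{j+1})/\tau)$, where $g_0\in C_c^\infty(-1,0)$ and $\int g_0^2=1$. Define $\bar v$ by \eqref{e:glue} with $v^-=v_j$, $v^+=v_{j+1}$ and $\chi'=g^2$. Its stress is $g^2\RR y_j+O(1)$ in $C^\alpha$. Put
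\[
W^2=2\|\RR y_j\|_0,\qquad \mu=\lceil\tau^{-1/2-\alpha}\rceil,\qquad
w=g\mu^{-1}\curl\sum_kW\gamma_k(\Id-W^{-2}\RR y_j)Z_k(\mu x),
\]
with $w=0$ if $y_j=0$.

By \eqref{e:osc} with $\Phi$ the identity, $\dv(w\otimes w+g^2\RR y_j)$ is the divergence of a matrix of size $g^2\mu^{\alpha-1}$ in $C^\alpha$. The other new terms are $\partial_tw$ and $\dv(\bar v\otimes w+w\otimes\bar v)$. So $V'=\bar v+w$ has a stress $R'$, supported in the interior of $J$, with
\[
\int_J\|R'\|_\alpha\le C\big(\tau+\mu^{\alpha-1}+\tau^{-1/2}\mu^{\alpha-1}+\tau^{1/2}\mu^\alpha\big)\to0 .
\]
Moreover,
\[
\|w\|_{L^pC^\beta}\le C\tau^{1/p-1/2}\mu^\beta\to0,\qquad \|w\|_{L^2C^0}^2\lesssim W^2+o(1).
\]
Given a small $d$, a small enough $\tau$ therefore makes each step $[s_j,s_{j+1}]$ a packet of range $d$ with solution $v_j$. The two estimates follow, the second from \eqref{e:jumps}.
\end{proof}

\subsection{Refining a packet}
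Let $I_0$ be the middle subinterval of length $K^{-25}|I|$. In \eqref{e:shear} choose smooth $a_i$, supported in the interior of $I_0$, with $a_i\lesssim d/|I_0|$ and $|a_i'|\lesssim d/|I_0|^2$. Let $w=(\nabla\Phi)^{-1}\sigma\circ\Phi$. Then $v+w$ has stress $R_w=\nabla\Delta^{-1}(D_vw+w\cdot\nabla v)+w\otimes w$, and
\[
\|w\|_{L^pC^\beta}\lesssim d^{1-\beta-\frac12(1-\frac1p)}K^{28},\qquad \|w\|_{L^2C^0}^2\lesssim d^{3/2}K^{25},\qquad \int\|R_w\|_\alpha\lesssim d^{1/2-\alpha}K^{28}.
\]
The first exponent is positive, because $1-\beta>2(1-1/p)$. For small $\theta$, the last bound is at most $d^{1/3}$.

Apply Lemma~\ref{l:soft} to $v+w$ on $I_0$ and to $V$ on $J$, with $\delta\ll dK^{-14}$. This fixes the number of packets there. We give them the range $d_*=2^{-N}d/K$, where $N$ is chosen last and is large.

All other children have $V=v$. Just after $I_0$ put one of range $d/K$. Going backwards in time from $I_0$, put packets of range $2^{-j}d/K$ for $0\le j<N$. Each of these has length equal to the square root of its range, so their total length is at most $5\sqrt{d/K}\ll|I|$. The two intervals that remain in $I\setminus J$ are packets of range $d_*$.

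\subsection{Conclusion}
Start by cutting $[0,T]$ into finitely many packets of one small range $d_0$, with $V=v=\bar u$, and refine repeatedly. Let $u_n$ be the resulting smooth fields. For small $\theta$ and $\gamma$, each packet $I$ of the $n$-th generation satisfies
\[
\|u_{n+1}-u_n\|_{L^p(I;C^\beta)}^p+\|u_{n+1}-u_n\|^2_{L^2(I;C^0)}\le d^\gamma,\qquad \sum_{\text{children}}(d')^\gamma\le\tfrac12d^\gamma .
\]
So $u_n$ converges in $X$ to some $u$, and $\|u-\bar u\|_X\le\varepsilon$ if $d_0$ is small. By \eqref{e:packet} the stresses tend to zero in $L^1_tC^0_x$, so $u$ solves \eqref{e:euler}. On each packet, $\|u-V\|_{L^2(I;C^0)}^2\lesssim d^\gamma$.

As in Section~\ref{s:A}, induction on $n'-n$ gives $\int_I\|u_{n'}-v\|_0\le4d$. Indeed, for large $N$ the hypothesis for the children gives
\[
\int_{I_0}\|u_{n'}-v-w\|_0\le dK^{-14},\qquad \int_{I\setminus I_0}\|u_{n'}-v\|_0\le14d/K .
\]
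Hence every packet is a cell. If $J$ is empty, its first and last tenths lie in two children of range $d_*$, on which $\int\|u-v\|_0^2\lesssim d_*^\gamma$. So it is quiet when $N$ is large. In particular $I_\pm$ are quiet.

Conditions (C1)--(C3) now hold by construction. Each child has at most half the length of its parent and ratio at least $K^{1+\theta}$. The packets therefore form a cascade. \qed

\begin{thebibliography}{99}
\bibitem{AV} S. Armstrong, V. Vicol, \emph{Anomalous diffusion by fractal homogenization}, Ann. PDE 11 (2025).
\bibitem{BCV} T. Buckmaster, M. Colombo, V. Vicol, \emph{Wild solutions of the Navier--Stokes equations whose singular sets in time have Hausdorff dimension strictly less than 1}, J. Eur. Math. Soc. 24 (2022).
\bibitem{BDSV} T. Buckmaster, C. De Lellis, L. Sz\'ekelyhidi Jr., V. Vicol, \emph{Onsager's conjecture for admissible weak solutions}, Comm. Pure Appl. Math. 72 (2019).
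\bibitem{BSW} J. Burczak, L. Sz\'ekelyhidi Jr., B. Wu, \emph{Anomalous dissipation and Euler flows}, arXiv:2310.02934.
\bibitem{BSW2} J. Burczak, L. Sz\'ekelyhidi Jr., B. Wu, \emph{Scalar anomalous dissipation and optimal regularity via iterated homogenization}, arXiv:2604.13912.
\bibitem{CL} A. Cheskidov, X. Luo, \emph{Sharp nonuniqueness for the Navier--Stokes equations}, Invent. Math. 229 (2022).
\bibitem{CCS} M. Colombo, G. Crippa, M. Sorella, \emph{Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence}, Ann. PDE 9 (2023).
\bibitem{CET} P. Constantin, W. E, E. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994).
\bibitem{DS} S. Daneri, L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 224 (2017).
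\bibitem{DH} L. De Rosa, S. Haffter, \emph{Dimension of the singular set of wild H\"older solutions of the incompressible Euler equations}, Nonlinearity 35 (2022).
\bibitem{DEIJ} T. Drivas, T. Elgindi, G. Iyer, I.-J. Jeong, \emph{Anomalous dissipation in passive scalar transport}, Arch. Ration. Mech. Anal. 243 (2022).
\bibitem{EL} T. Elgindi, K. Liss, \emph{Norm growth, non-uniqueness, and anomalous dissipation in passive scalars}, arXiv:2309.08576.
\bibitem{HCR1} E. Hess-Childs, K. Rowan, \emph{A universal total anomalous dissipator}, arXiv:2501.18526.
\bibitem{HCR2} E. Hess-Childs, K. Rowan, \emph{Turbulent and intermittent phenomena in a universal total anomalous dissipator}, arXiv:2508.00115.
\bibitem{HT} L. Huysmans, E. Titi, \emph{Non-uniqueness and inadmissibility of the vanishing viscosity limit of the passive scalar transport equation}, arXiv:2307.00809.
\bibitem{Is} P. Isett, \emph{A proof of Onsager's conjecture}, Ann. of Math. 188 (2018).
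\end{thebibliography}

\end{document}
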